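\documentclass[11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\U}{\mathbb{U}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\CR}{\mathrm{CR}}
\newcommand{\SLE}{\mathrm{SLE}}
\newcommand{\md}{\operatorname{mod}}
\newcommand{\sym}{\operatorname{sym}}
\newcommand{\LA}{\mathcal{A}}
\newcommand{\LD}{\mathcal{D}}
\newcommand{\LO}{\mathcal{O}}
\newcommand{\LS}{\mathcal{S}}
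\newcommand{\LX}{\mathcal{X}}
\newcommand{\mm}{\mathsf{m}}
\newcommand{\nn}{\mathsf{n}}
\newcommand{\pp}{\mathsf{p}}
\newcommand{\jj}{\mathsf{j}}
\newcommand{\bl}{\mathsf{b}}
\newcommand{\wh}{\mathsf{w}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Arms of critical percolation in an annulus: \\ exact probabilities and a trace formula}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We compute the scaling limit of the probability of every polychromatic arm event for critical site percolation on the triangular lattice, in a smooth annulus of arbitrary modulus. More precisely, we find the law of the cyclic sequence of colors in a maximal family of disjoint arms, on the event that both colors occur. The answer is an explicit series in the Coulomb gas weights of multiradial $\SLE_6$. For alternating colors, this proves the formula for the number of crossing clusters that Cardy predicted in 2002. For the other color sequences, such as the three-arm and five-arm events, we know of no earlier prediction.

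The main tool is a trace formula for conformal restriction measures. It turns a computation in the annulus into one in a simply connected domain, at the cost of Euler's product, which appears as the Jacobian of a fixed point equation for conformal maps.
\end{abstract}

\tableofcontents

\section{Introduction}

In the Coulomb gas description of critical planar models, $p$ curves meeting at an interior point are created by a bulk field that carries an electric and a magnetic charge. The corresponding random object is multiradial SLE. It was constructed by Healey~\&~Lawler~\cite{HL21}. Huang, Peltola~\&~Wu~\cite{HPW25} allowed the curves to spiral, proved the resampling and boundary perturbation properties for $\kappa\le4$, and identified the conformal weights of the field. Without spiral, the scaling dimension is
\begin{equation}\label{eq:weight}
2\Delta(\mathfrak{e}_{0,p/2})=\frac{4p^2-(\kappa-4)^2}{8\kappa},\qquad\text{which equals}\quad\frac{p^2-1}{12}\quad\text{when }\kappa=6 .
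\end{equation}
The Coulomb gas claims much more than this exponent. If the point is opened into a hole of finite size, then the probability that $p$ curves reach the hole should be an explicit series in the dimensions~\eqref{eq:weight}.

\smallskip

The basic test of this claim is critical percolation, where $\kappa=6$. For $p\ge2$, the number $(p^2-1)/12$ is the exponent of the event that $p$ disjoint arms, not all of one color, cross an annulus. This was predicted in~\cite{SD87,ADA99} and proved by Smirnov~\&~Werner~\cite{SW01}. Sharp asymptotics, with unidentified constants, were obtained in~\cite{DGLZ24}. Cardy~\cite{Car02,Car06} predicted the exact probability of $n$ crossing clusters, for every $n$ and every annulus. Dub\'edat~\cite{Dub04} described the two-arm probability by a partial differential equation. The closest earlier result is due to Sun, Xu~\&~Zhuang~\cite{SXZ24}, who used Liouville quantum gravity and the method of~\cite{ARS22} to compute the probabilities of one arm and of two arms. They list Cardy's formula for $2n$ alternating arms among the predictions that their method does not reach. To our knowledge, no exact formula has been proved for any arm event with three or more arms. Related exact results in the annulus concern non-contractible loops~\cite{ARS22,JSW26} and level lines of the free field~\cite{HLW26}.

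\smallskip

The present work computes all polychromatic arm probabilities. We start from the boundary perturbation property. At central charge zero, it says that the intensity measure of interfaces does not feel the domain at all. We show that this property determines how the measure behaves when a strip is rolled up into an annulus. Liouville quantum gravity is not used.

\medskip

The article is organized as follows. Section~\ref{subsec:setup} fixes the notation, Section~\ref{subsec:results} states the exact formulas, and Section~\ref{subsec:trace} states the trace formula. We prove the trace formula in Section~\ref{sec:trace}, which involves no percolation. Section~\ref{sec:quads} treats percolation in simply connected domains and constructs the intensity measure of interfaces. Section~\ref{sec:annulus} passes to the annulus and proves the main results. Appendix~\ref{app:sle} contains the one SLE computation that we need.

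\subsection{Arms and words}\label{subsec:setup}

\paragraph*{Annuli.}
Color each face of the hexagonal lattice of mesh $\delta$ black ($\bl$) or white ($\wh$), independently and with probability $1/2$. Let $A\subset\C$ be a doubly connected domain bounded by two disjoint $C^2$ Jordan curves. Define $r\in(0,1)$ by requiring that $A$ is conformally equivalent to $\{r<|z|<1\}$. Let $A_\delta$ be the largest connected union of hexagons contained in $A$. An \emph{arm} is a self-avoiding path of hexagons of one color that joins the two boundary components of $A_\delta$. Arms are \emph{disjoint} if they share no hexagon. An \emph{interface} is a path of lattice edges, each of which separates a black hexagon from a white one.

\paragraph*{Words.}
A \emph{cyclic word} $\sigma$ is a finite sequence of letters $\bl,\wh$, considered up to rotation. It is \emph{polychromatic} if both letters occur. We write $\sym(\sigma)$ for the number of rotations that fix a representative of $\sigma$. The \emph{arm event} $\LA_\sigma$ is the event that there are disjoint arms whose colors, read counterclockwise, form $\sigma$.

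Suppose that arms of both colors exist. The interfaces that join the two boundary components then cut $A_\delta$ into sectors, and each sector contains arms of one color only. Hence all families of disjoint arms of maximal cardinality have the same cyclic word of colors, which we denote by $\omega_\delta$. If arms of both colors do not exist, we set $\omega_\delta=\emptyset$. For polychromatic $\sigma$, the event $\LA_\sigma$ occurs if and only if $\omega_\delta$ \emph{contains} $\sigma$, meaning that $\sigma$ is obtained from $\omega_\delta$ by deleting letters.

\subsection{Exact arm probabilities}\label{subsec:results}

For $p\ge2$, define numbers $c_{p,k}$ and a function $W_p$ by
\begin{equation}\label{eq:Wp}
\Big(\frac{\xi}{1+\sqrt3\,\xi+\xi^2}\Big)^{p}=\sum_{k\ge p}c_{p,k}\,\xi^k,
\qquad
W_p(r):=\frac{3^{(p-1)/2}}{2\prod_{i\ge1}(1-r^{2i})}\;\sum_{k\ge p}k\,c_{p,k}\;r^{\frac{k^2-1}{12}} .
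\end{equation}
The roots of $1+\sqrt3\,\xi+\xi^2$ lie on the unit circle, so
\begin{equation}\label{eq:cbound}
|c_{p,k}|\le\binom{k+p-1}{2p-1}\le4^k .
\end{equation}

\begin{theorem}\label{thm:main}
For every annulus $A$ as above and every polychromatic cyclic word $\sigma$ of length $p$, we have
\[
\lim_{\delta\to0}\PP[\omega_\delta=\sigma]=\frac{W_p(r)}{\sym(\sigma)} .
\]
\end{theorem}

We prove Theorem~\ref{thm:main} and the next two corollaries in Section~\ref{subsec:mainproof}.

\begin{corollary}[Arm events]\label{cor:arms}
Let $\sigma$ be a polychromatic cyclic word of length $p$. Let $n_j(\sigma)$ be the number of sequences in $\{\bl,\wh\}^j$ whose cyclic word contains $\sigma$. Then
\[
\lim_{\delta\to0}\PP[\LA_\sigma]=\sum_{j\ge p}\frac{n_j(\sigma)}{j}\,W_j(r).
\]
As $r\to0$, the right-hand side is asymptotic to
\[
\frac{p\;3^{(p-1)/2}}{2\,\sym(\sigma)}\;r^{\frac{p^2-1}{12}} .
\]
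\end{corollary}

For example, the leading terms for $\bl\bl\wh$, for $\bl\wh\bl\wh$, and for $\bl\wh\bl\wh\bl$ are $\frac92\,r^{2/3}$, $3\sqrt3\,r^{5/4}$, and $\frac{45}2\,r^{2}$, respectively.

\begin{corollary}[Cardy's formula for crossing clusters]\label{cor:cardy}
Let $2N_\delta$ be the number of interfaces that join the two boundary components of $A_\delta$. For every $n\ge1$, we have
\[
\lim_{\delta\to0}\PP[N_\delta=n]=\frac{3^{\,n-1/2}}{\prod_{i\ge1}(1-r^{2i})}\;\sum_{k\ge n}(-1)^{k-n}\,\frac kn\binom{k+n-1}{2n-1}\,r^{\frac{4k^2-1}{12}} .
\]
\end{corollary}

When $N_\delta\ge1$, it is the number of black clusters that cross the annulus.

\begin{remark}
Summing Theorem~\ref{thm:main} over all polychromatic words gives
\[
\lim_{\delta\to0}\PP[\LA_{\bl\wh}]=\frac{1}{\sqrt3\,\prod_{i\ge1}(1-r^{2i})}\sum_{k\ge1}\Big(\cos\frac{k\pi}6+\cos\frac{5k\pi}6-2\cos\frac{k\pi}2\Big)\,r^{\frac{k^2-1}{12}} .
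\]
This is the two-arm formula of~\cite{SXZ24}, which our proof does not use.
\end{remark}

\begin{remark}
Our method needs an interface to cut along, so it does not give the monochromatic arm probabilities. These have different exponents~\cite{BN11,NQSZ23}, and for one and two arms they are computed in~\cite{SXZ24}. We also do not record the winding of the arms, so only the weights without spiral appear.
\end{remark}

\subsection{A trace formula for restriction measures}\label{subsec:trace}

\paragraph*{Domains.}
We write $\U$ for the unit disc and $\HH$ for the upper half-plane. A set is \emph{symmetric} if it is invariant under complex conjugation. Let $\LD$ be the space of symmetric simply connected domains $D\subsetneq\C$ that contain $0$. Let $f_D\colon\U\to D$ be the conformal bijection with $f_D(0)=0$ and $\CR(D):=f_D'(0)>0$. Its Taylor coefficients are real. We give $\LD$ the Carath\'eodory topology, which is that of locally uniform convergence of $f_D$.

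Let $\LX$ be the space of pairs $Y=(D,K)$, where $D\in\LD$ and $K\supset D$ is a symmetric compact connected set with connected complement. We use the Carath\'eodory topology for $D$, and for $\hat\C\setminus K$ seen from $\infty$. A curve in $\HH$ from the negative to the positive real axis gives such a pair after reflection. The domain $D$ is the region that it cuts off around $0$, and $K$ is its filled hull.

A ring domain that is conformally equivalent to $\{\ee^{-\ell}<|z|<1\}$ has \emph{modulus} $\ell$. For $\Omega\in\LD$, we write $\md(\Omega\setminus K)$ for the modulus of $\Omega\setminus K$ if $K\subset\Omega$, and we set $\md(\Omega\setminus K)=0$ otherwise.

\begin{definition}
A \emph{restriction measure} is a Borel measure $\mm$ on $\LX$, finite on compact sets, with the following property. For every $\Omega\in\LD$, the map $(D,K)\mapsto(f_\Omega(D),f_\Omega(K))$ sends $\one\{K\subset\U\}\,\mm$ to $\one\{K\subset\Omega\}\,\mm$.
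\end{definition}

This is the boundary perturbation property at central charge zero, in the form studied in~\cite{LSW03,Wer08}. Taking large discs for $\Omega$ shows that $\mm$ is invariant under dilations. Hence there is a measure $\nn$ on $\{Y\in\LX\colon\CR(D)=1\}$, which we call the \emph{shape measure}, such that
\begin{equation}\label{eq:shape}
\int F\,\ud\mm=\int_0^\infty\frac{\ud a}{a}\int F(aD,aK)\,\nn(\ud Y),\qquad F\ge0 .
\end{equation}

\begin{theorem}[Trace formula]\label{thm:trace}
Let $\mm$ be a restriction measure. For every $q\in(0,1)$ and every Borel function $G\colon[0,\infty)\to[0,\infty)$ with $G(0)=0$, we have
\begin{equation}\label{eq:trace}
\int G\big(\md(D\setminus qK)\big)\,\nn(\ud Y)=\frac1{\prod_{i\ge1}(1-q^i)}\int G\big(\md(\U\setminus qK)\big)\,\nn(\ud Y).
\end{equation}
\end{theorem}

The left-hand side concerns curves that avoid their own image under $z\mapsto qz$, that is, curves that cross the annulus $\HH/(z\sim qz)$. The right-hand side concerns curves in a fixed half-disc.

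The proof views the left-hand side as the trace of a random composition operator $f\mapsto q^{-1}f\circ\psi$, where $\psi'(0)=q$. This operator is triangular in the Taylor coefficients of $f$, and its fixed point is the Koenigs function of $\psi$. Computing traces from fixed points is an idea of Atiyah~\&~Bott~\cite{AB67} and Ruelle~\cite{Rue76}. The action of conformal maps on Taylor coefficients is a standard source of Virasoro representations for SLE~\cite{BB04,BJ24}. Compositions of independent conformal maps were used for nested loops in~\cite{SSW09,KW16}.

\section{The trace formula}\label{sec:trace}

This section gathers two facts on the Carath\'eodory topology and then proves Theorem~\ref{thm:trace}. We refer to~\cite{Pom92} for the classical results on conformal maps.

\subsection{Preliminaries on domains}

By Koebe's theorems, the class $\LS:=\{f_D\colon D\in\LD,\ \CR(D)=1\}$ is compact. So are the sets $\{Y\in\LX\colon\eps\U\subset D,\ K\subset\eps^{-1}\overline\U\}$. In particular, $\nn\{K\subset M\U\}<\infty$ for every $M$.

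\begin{lemma}\label{lem:mod}
For each $\ell>0$ there is $\rho<1$ such that $\md(\Omega\setminus K)\ge\ell$ implies $K\subset f_\Omega(\rho\U)$. The function $(\Omega,K)\mapsto\md(\Omega\setminus K)$ is continuous. Where it is positive, the ring $\Omega\setminus K$ varies continuously in the Carath\'eodory sense.
\end{lemma}

\begin{proof}
The first claim follows from Gr\"otzsch's extremal ring theorem. Let $\Omega_i\to\Omega$ and $K_i\to K$. If $K\subset\Omega$, choose a Jordan curve in $\Omega\setminus K$ that surrounds $K$. For large $i$, it lies in $\Omega_i$ and avoids $K_i$, so $K_i\subset\Omega_i$. The rings $\Omega_i\setminus K_i$ then converge to $\Omega\setminus K$ in the kernel sense, with non-degenerate complementary components. Hence their moduli and uniformizing maps converge. Conversely, if $\md(\Omega_i\setminus K_i)\ge\ell>0$ for infinitely many $i$, then the first claim gives $K\subset f_\Omega(\rho\overline\U)\subset\Omega$.
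\end{proof}

A \emph{test set} is a symmetric closed Jordan domain $B$ with $0$ in its interior. We write $B\Subset B_1$ if $B$ lies in the interior of $B_1$. A \emph{test ring} is a set $R=\Omega\setminus B$, where $\Omega\in\LD$ is a bounded Jordan domain and $B\subset\Omega$ is a test set. We write $R_1\Subset R$ if $\overline{R_1}\subset R$. The sets
\[
E(B):=\{D\in\LD\colon B\subset D\},\qquad E(R):=\{(D,K)\in\LX\colon B\subset D,\ K\subset\Omega\}
\]
are open. Together with the empty set, each of these two families is closed under intersections. Each has a countable subfamily that separates points and covers the space. Therefore, a measure on $\LD$ is determined by the masses of the sets $E(B)$ if these are finite, and likewise on $\LX$.

\begin{lemma}\label{lem:identify}
Let $B$ be a test set, and let $\mu_\delta$ be measures carried by a common compact subset of $\LD$. Suppose that their total masses converge to a finite number $F(B)$, and that $\mu_\delta(E(B_1))\to F(B_1)$ for every test set $B_1\Supset B$. Suppose also that
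\[
F(B_1)=\sup_{B_2\Supset B_1}F(B_2)\qquad\text{for }B_1=B\text{ and for every }B_1\Supset B.
\]
Then $\mu_\delta$ converges weakly to the unique measure $\mu$ carried by $E(B)$ such that $\mu(E(B_1))=F(B_1)$ for all $B_1\Supset B$. The same holds on $\LX$, with test rings $R_2\Subset R_1\Subset R$ in place of test sets.
\end{lemma}

\begin{proof}
Let $\mu$ be a subsequential limit. The set $E(B_1)$ is open, and it contains the closure of $E(B_2)$ whenever $B_2\Supset B_1$. Hence $F(B_2)\le\mu(E(B_1))\le F(B_1)$, and so $\mu(E(B_1))=F(B_1)$. The total mass of $\mu$ is $F(B)=\sup_{B_1\Supset B}\mu(E(B_1))$, so $\mu$ is carried by $E(B)$. These values determine $\mu$. The proof for rings is identical.
\end{proof}

\subsection{Fixed points of conformal maps --- proof of Theorem~\ref{thm:trace}}

\begin{proof}[Proof of Theorem~\ref{thm:trace}]
It suffices to treat continuous $G$ with compact support in $(0,\infty)$. By Lemma~\ref{lem:mod} and the growth theorem, every integrand below is then bounded and vanishes outside a set $\{K\subset M\U\}$, locally uniformly in the parameters. This set has finite $\nn$-measure, which justifies each use of dominated convergence.

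\medskip

{\bf Step~1. Restriction at a fixed conformal radius.}
Let $g=f_\Omega$ for some $\Omega\in\LD$, and let $b=g'(0)$. We claim that, for every $a>0$ and every continuous function $F$ on $\LS$,
\begin{equation}\label{eq:fixedCR}
\int G\big(\md(\Omega\setminus aK)\big)\,F(f_D)\,\nn(\ud Y)
=\int G\big(\md(\U\setminus\tfrac abK)\big)\,F\big(a^{-1}g\circ(\tfrac abf_D)\big)\,\nn(\ud Y).
\end{equation}
To see this, integrate both sides against $\varphi(a)\,\ud a/a$, where $\varphi$ is continuous with compact support in $(0,\infty)$. By~\eqref{eq:shape}, we obtain the two sides of
\[
\int\varphi(\CR(D))\,G\big(\md(\Omega\setminus K)\big)\,F\Big(\frac{f_D}{\CR(D)}\Big)\,\ud\mm
=\int\varphi(b\,\CR(D))\,G\big(\md(\U\setminus K)\big)\,F\Big(\frac{g\circ f_D}{b\,\CR(D)}\Big)\,\ud\mm ,
\]
which holds by the restriction property. Both sides of~\eqref{eq:fixedCR} are continuous in $a$, so the claim follows.

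\medskip

{\bf Step~2. A finite-dimensional fixed point formula.}
Fix $s\in(q,1)$ and $N\ge2$. Let $\jj(f)\in\R^{N-1}$ be the vector of Taylor coefficients of $f$ of orders $2,\ldots,N$. For $x=(x_2,\ldots,x_N)$, set $P_x(z):=z+\sum_{i=2}^Nx_iz^i$. As $N\to\infty$, we have $P_{\jj(f)}\to f$ locally uniformly on $\U$, uniformly over $f\in\LS$. By compactness of $\LS$ and Hurwitz's theorem, for all large $N$ there is an open neighborhood $O$ of the compact set $\jj(\LS)$ such that $P_x$ is univalent on $s\U$ for all $x\in O$.

Let $h_\eps\ge0$ be continuous on $\R^{N-1}$, with integral one and support in the $\eps$-ball around $0$. Apply~\eqref{eq:fixedCR} with
\[
g=P_x(s\,\cdot),\qquad b=s,\qquad a=q,\qquad F(f)=h_\eps(\jj(f)-x),
\]
and integrate over $x\in O$. As $\eps\to0$, the left-hand side converges to
\begin{equation}\label{eq:lhsN}
\int G\big(\md(P_{\jj(f_D)}(s\U)\setminus qK)\big)\,\nn(\ud Y).
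\end{equation}
The right-hand side equals
\begin{equation}\label{eq:rhsN}
\int G\big(\md(s\U\setminus qK)\big)\Big(\int_Oh_\eps(\Lambda_\psi(x))\,\ud x\Big)\nn(\ud Y),
\end{equation}
where $\psi:=qf_D$ and $\Lambda_\psi(x):=\jj(q^{-1}P_x\circ\psi)-x$.

Only those $Y$ with $\psi(\U)\subset s\U$ contribute. Since $\psi'(0)=q$, the map $\Lambda_\psi$ is affine, and its linear part is triangular with diagonal entries $q-1,q^2-1,\ldots,q^{N-1}-1$. The Taylor coefficients of $\psi$ are bounded by one, so the inverse of this linear part is bounded uniformly in $\psi$.

By Koenigs' theorem~\cite[Section~8]{Mil06}, the normalized iterates $q^{-i}\psi^{\circ i}$ converge to a function $\chi\in\LS$ with $q^{-1}\chi\circ\psi=\chi$. Thus $\Lambda_\psi$ vanishes at the point $\jj(\chi)\in\jj(\LS)$. It follows that, for all small $\eps$ and uniformly in $\psi$, the function $h_\eps\circ\Lambda_\psi$ is supported in $O$. The inner integral in~\eqref{eq:rhsN} then equals $\prod_{i=1}^{N-1}(1-q^i)^{-1}$. Therefore,~\eqref{eq:lhsN} equals
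\[
\prod_{i=1}^{N-1}(1-q^i)^{-1}\int G\big(\md(s\U\setminus qK)\big)\,\nn(\ud Y).
\]

\medskip

{\bf Step~3. Removing the cutoffs.}
As $N\to\infty$, we have $P_{\jj(f_D)}(s\U)\to f_D(s\U)$ in $\LD$. As $s\uparrow1$, we have $f_D(s\U)\to D$ and $s\U\to\U$. Taking these two limits in turn and using Lemma~\ref{lem:mod}, we obtain~\eqref{eq:trace}.
\end{proof}

\section{Crossings of quads}\label{sec:quads}

The goal of this section is to construct the restriction measure of percolation interfaces (Proposition~\ref{prop:measure}) and to evaluate the right-hand side of~\eqref{eq:trace} for it (Proposition~\ref{prop:density}).

\subsection{Preliminaries on percolation}\label{subsec:perc}

\paragraph*{Quads.}
A \emph{discrete quad} is a Jordan domain made of hexagons, with four marked boundary vertices, each of which belongs to exactly one of its hexagons. These vertices divide the boundary into left, bottom, right, and top sides. The quad has \emph{modulus} $\ell$ if it is the conformal image of the half-ring $\{\ee^{-\ell}<|z|<1\}\cap\HH$, with the outer semicircle sent to the left side and the inner one to the right side. A \emph{crossing} is a self-avoiding path of hexagons of one color from the top side to the bottom side.

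We say that discrete quads $Q_\delta$ \emph{converge with modulus} $\ell\in(0,\infty)$ if they are uniformly bounded, their moduli tend to $\ell$, and these conformal maps converge locally uniformly to a conformal map. This is Carath\'eodory convergence with marked points.

\paragraph*{Known results.}
Besides the Harris and BK inequalities and the RSW estimates (see~\cite{Wer09}), we use the following two theorems.
\begin{itemize}
\item[(CS)] \emph{Cardy--Smirnov formula} (\cite{Smi01}; see~\cite{BCL10,KS21} for general domains). If $Q_\delta$ converges with modulus $\ell$, then the probability of a black crossing tends to Cardy's function $\pi_1(\ell)$. This function is continuous, with $\pi_1(0)=0$ and $0<1-\pi_1(\ell)\le C\ee^{-\ell/3}$. By duality, the probability of a path of a given color from the left side to the right side tends to $1-\pi_1(\ell)$.
\item[(6A)] \emph{Six-arm estimate}~\cite{SW01,Nol08}. There are $\alpha>2$ and $C<\infty$ such that, for $0<\eps<d$ and all small $\delta$, six arms of alternating colors cross $\{\eps<|z-x|<d\}$ with probability at most $C(\eps/d)^\alpha$.
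\end{itemize}

\paragraph*{The word of a quad.}
Take the leftmost crossing of either color in a discrete quad, then the leftmost crossing strictly to its right, and so on. Their colors form the \emph{word} $u_1\cdots u_J$ of the quad. The length $J\ge0$ is the maximal number of disjoint crossings, and the number of letters $\bl$ is the maximal number of disjoint black crossings.

We call an interface from the top side to the bottom side \emph{positive} if it has black on its left and white on its right. We write $H(\gamma)$ for the set of hexagons that have an edge on an interface $\gamma$. The first part of the next lemma is the color switching argument of~\cite{ADA99}.

\begin{lemma}\label{lem:word}
\begin{enumerate}
\item Conditionally on $J$, the word is uniform on $\{\bl,\wh\}^J$.
\item The positive interfaces correspond to the indices $j$ with $u_{j-1}u_j=\bl\wh$. If $\gamma$ corresponds to $j$, then the part of the quad to the left of $H(\gamma)$ has word $u_1\cdots u_{j-2}$.
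\end{enumerate}
\end{lemma}

\begin{proof}
The region to the right of the $j$th crossing is found without looking at the colors inside it. Exchanging the two colors in this region therefore preserves the law. It leaves all later regions unchanged, and it flips the letters $u_{j+1},\ldots,u_J$. The same holds for $j=0$, with the whole quad as the region. This proves the first claim.

The top-to-bottom interfaces cut the quad into sectors. Each sector has crossings of exactly one color, and neighboring sectors have different colors. This gives the correspondence. The set $H(\gamma)$ contains a crossing on each side of $\gamma$. A crossing avoids $H(\gamma)$ if and only if another crossing, disjoint from it, lies between it and $\gamma$. Hence removing $H(\gamma)$ removes exactly one letter on each side of $\gamma$.
\end{proof}

\paragraph*{Charts.}
Let $R=\Omega\setminus B$ be a test ring. An \emph{$R$-chart} is a convergent sequence of discrete quads $Q_\delta$, together with conformal maps $\psi_\delta$ from $Q_\delta$ onto upper halves of symmetric rings that surround $0$, such that:
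\begin{itemize}
\item the images of the left and right sides converge, in the Hausdorff metric, to the upper halves of $\partial\Omega$ and $\partial B$, respectively, and the other two sides are mapped into $\R$;
\item the largest diameter of the image of a hexagon tends to zero.
\end{itemize}
The chart is \emph{standard} if $\Omega=\U$ and the left sides are mapped onto the unit semicircle.

Any sequence that converges with modulus $\md R$ admits an $R$-chart, which can be taken standard if $\Omega=\U$. Indeed, map $Q_\delta$ onto the upper half of $\Omega\setminus s_\delta B$, where $s_\delta\to1$ is chosen to match the moduli. The images of the hexagons are small by the Beurling estimate.

Let $R_1\Subset R$. The hexagons whose images lie in $R_1\cup\R$, and do not meet $\partial R_1$, have a main component. It is a discrete quad, and these \emph{subquads} converge with modulus $\md R_1$. The same holds if only the inner boundary of $R$ is moved.

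Let $H$ be a connected set of closed hexagons that joins the top and bottom sides. The union of $\psi_\delta(H)$ and its mirror image separates $0$ from $\infty$. Let $D$ be the component of $0$ in its complement, and let $K$ be the complement of the unbounded component. We call $(D,K)\in\LX$ the \emph{pair} of $H$. The pair of an interface $\gamma$ is the pair of $H(\gamma)$.

We will often use the following form of weak convergence. Suppose that $\mu_\delta\to\mu$ weakly, that the functions $g_\delta$ are uniformly bounded, and that for $\mu$-almost every $x$ we have $g_\delta(x_\delta)\to g(x)$ whenever $x_\delta\to x$. Then
\begin{equation}\label{eq:weak}
\int g_\delta\,\ud\mu_\delta\to\int g\,\ud\mu .
\end{equation}

\subsection{Successive leftmost crossings}

The scaling limit of the region to the right of the leftmost black crossing is described by the next lemma, which we prove in Appendix~\ref{app:sle}.

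\begin{lemma}\label{lem:sle}
There is a random conformal map $\phi\colon\U\to\U$, with real coefficients, $\phi(0)=0$, and $\phi'(0)>0$, such that $\PP[B\subset\phi(\U)]=\pi_1(\md(\U\setminus B))$ for every test set $B$. Moreover,
\begin{equation}\label{eq:theta}
\E[\phi'(0)^\lambda]=\theta(\lambda):=\frac{\sqrt3}{2\cos\big(\frac\pi6\sqrt{1-24\lambda}\big)},\qquad\lambda\ge0 .
\end{equation}
\end{lemma}

Let $\Phi_j:=\phi_1\circ\cdots\circ\phi_j$, where the $\phi_i$ are independent copies of $\phi$.

\begin{proposition}\label{prop:words}
There are continuous functions $\pp_n\colon(0,\infty)\to[0,1]$, $n\ge0$, with sum one, such that $\PP[J=n]\to\pp_n(\ell)$ whenever $Q_\delta$ converges with modulus $\ell$. All moments of $J$ converge as well. Writing $\bar\pp_k:=\sum_{n\ge k}\pp_n$, we have, for every test set $B\subset\U$ and every $j\ge1$,
\begin{equation}\label{eq:negbin}
\PP[B\subset\Phi_j(\U)]=\sum_{k\ge j}\binom{k-1}{j-1}\,2^{-k}\;\bar\pp_k\big(\md(\U\setminus B)\big).
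\end{equation}
\end{proposition}

\begin{proof}
We first prove the following claim by induction on $j$. If $B\subset\U$ is a test set and $Q_\delta$ converges with modulus $\md(\U\setminus B)$, then the probability of $j$ disjoint black crossings tends to $\PP[B\subset\Phi_j(\U)]$. In particular, this limit is a function $\pi_j$ of the modulus alone.

The case $j=1$ is (CS) together with Lemma~\ref{lem:sle}. For $j\ge2$, take a standard $(\U\setminus B)$-chart. Let $\mu_\delta$ be the law of the domain $D$ in the pair of the leftmost black crossing, restricted to the event that this crossing exists. For $B_1\Supset B$, we have $B_1\subset D$ if and only if the subquad corresponding to $\U\setminus B_1$ has a black crossing. By (CS) and Lemma~\ref{lem:identify}, the measure $\mu_\delta$ converges to the law of $\phi(\U)$ restricted to $\{B\subset\phi(\U)\}$.

Given $D$, the colors to the right of the crossing are independent and fair. Suppose that $D_\delta\to D$ with $B\subset D$. Then the corresponding regions are discrete quads that converge with modulus $\md(D\setminus B)$. By the induction hypothesis, the probability of $j-1$ further black crossings tends to
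\[
\pi_{j-1}(\md(D\setminus B))=\PP\big[f_D^{-1}(B)\subset\Phi_{j-1}(\U)\big].
\]
Now~\eqref{eq:weak} completes the induction.

By the BK inequality, $\PP[J\ge2j]\le2\,\PP[\text{there is a black crossing}]^j$. Since $\pi_1(\ell)<1$, the length $J$ has uniformly exponential tails. We have shown that the number $J_\bl$ of letters $\bl$ converges in law. By Lemma~\ref{lem:word}, $\E[z^{J_\bl}]=\E[(\frac{1+z}2)^J]$. Hence the generating function of $J$ converges on $[1/2,1]$, and $J$ converges in law, with all moments, to a limit that depends only on $\ell$. The functions $\pp_n$ are continuous by a diagonal argument, because the convergence holds along every convergent sequence of quads.

Finally, the $j$th letter $\bl$ is in position $k$ with probability $\binom{k-1}{j-1}2^{-k}\,\PP[J\ge k]$. Summing over $k$ and letting $\delta\to0$ gives~\eqref{eq:negbin}.
\end{proof}

From now on we set $\pp_n(0):=0$ for all $n\ge0$.

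\subsection{The intensity measure of interfaces}

\begin{proposition}\label{prop:measure}
There is a restriction measure $\mm$ with the following property. In every $R$-chart, the expected counting measure of the pairs of positive interfaces converges weakly to the restriction of $\mm$ to $E(R)$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:word}, the expected number of positive interfaces in a discrete quad is $\frac14\E[(J-1)_+]$. For quads that converge with modulus $\ell$, it tends to
\[
\mathsf e(\ell):=\frac14\sum_{n\ge1}(n-1)\,\pp_n(\ell).
\]
This function is continuous, by the same diagonal argument as above.

Fix an $R$-chart and a test ring $R_1\Subset R$. The positive interfaces whose pairs lie in $E(R_1)$ are exactly the positive interfaces of the subquad corresponding to $R_1$. By Lemma~\ref{lem:identify}, the expected counting measure converges to the unique measure carried by $E(R)$ that gives mass $\mathsf e(\md R_1)$ to $E(R_1)$ for each $R_1\Subset R$. By uniqueness, these limits are consistent as $R$ varies. They therefore define a measure $\mm$ on $\LX$, finite on compact sets, with
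\[
\mm(E(R))=\mathsf e(\md R)\qquad\text{for every test ring }R .
\]
Let $\Omega\in\LD$. The map $f_\Omega$ sends test rings with closure in $\U$ to test rings with closure in $\Omega$, and it preserves their moduli. These rings determine the measures $\one\{K\subset\U\}\,\mm$ and $\one\{K\subset\Omega\}\,\mm$. Hence $\mm$ has the restriction property.
\end{proof}

In what follows, $\mm$ is this measure and $\nn$ is its shape measure.

\subsection{The law of the conformal radius}

For $p\ge2$ and $t>0$, define
\begin{equation}\label{eq:rho}
\varrho_p(t):=3^{p/2}\sqrt{\frac\pi6}\;t^{-3/2}\,\ee^{t/24}\sum_{k\ge p}k\,c_{p,k}\;\ee^{-\frac{\pi^2k^2}{6t}} .
\end{equation}
By~\eqref{eq:cbound}, the functions $\varrho_p$ and $\sum_p2^p\varrho_p$ are continuous. Put $\xi:=\exp(-\frac\pi6\sqrt{24\lambda-1})$ for $\lambda>1/24$. Then
\[
\hat\varrho(\lambda):=\frac{\theta(\lambda)}{1+\theta(\lambda)}=\frac{\sqrt3\,\xi}{1+\sqrt3\,\xi+\xi^2},
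\qquad
\xi^k=\int_0^\infty\ee^{-\lambda t}\;k\sqrt{\frac\pi6}\;t^{-3/2}\,\ee^{\frac t{24}-\frac{\pi^2k^2}{6t}}\,\ud t .
\]
Thus $\varrho_p$ has Laplace transform $\hat\varrho(\lambda)^p$ for all large $\lambda$.

\begin{proposition}\label{prop:density}
For every $n\ge0$ and every $t>0$, we have
\begin{equation}\label{eq:density}
\int\pp_n\big(\md(\U\setminus\ee^{-t}K)\big)\,\nn(\ud Y)=2^n\,\varrho_{n+2}(t).
\end{equation}
\end{proposition}

\begin{proof}
Let $\nu_n$ be the image of the measure $\pp_n(\md(\U\setminus K))\,\mm(\ud Y)$ under $Y\mapsto D$. By~\eqref{eq:shape}, the left-hand side of~\eqref{eq:density} is a density of $-\log\CR(D)$ under $\nu_n$.

\medskip

{\bf Step~1. Identifying $\nu_n$.}
Let $B\subset\U$ be a test set, and take a standard $(\U\setminus B)$-chart. We compute in two ways the expected number of positive interfaces $\gamma$ for which the word to the left of $H(\gamma)$ has length $n$.

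By Lemma~\ref{lem:word}, this number equals
\[
\PP[J\ge n+2,\ u_{n+1}u_{n+2}=\bl\wh]=\tfrac14\,\PP[J\ge n+2].
\]
On the other hand, the event that a given path $\gamma$ is a positive interface depends only on the colors in $H(\gamma)$. Conditionally on it, the colors to the left of $H(\gamma)$ are independent and fair. If the pairs converge to $(D,K)$ with $K\subset\U$, then these left regions converge with modulus $\md(\U\setminus K)$, by Lemma~\ref{lem:mod}. Propositions~\ref{prop:words} and~\ref{prop:measure}, together with~\eqref{eq:weak}, show that the expected number tends to $\nu_n(E(B))$. Therefore,
\begin{equation}\label{eq:nu}
4\,\nu_n(E(B))=\bar\pp_{n+2}\big(\md(\U\setminus B)\big).
\end{equation}
In particular, $\nu_n$ has total mass at most $1/4$.

\medskip

{\bf Step~2. The Laplace transform.}
By~\eqref{eq:negbin} and~\eqref{eq:nu}, for $j\ge2$ the law of $\Phi_j(\U)$ equals $\sum_{k\ge j}\binom{k-1}{j-1}2^{2-k}\nu_{k-2}$. Fix $\lambda\ge0$ and set $b_k:=2^{2-k}\int\CR(D)^\lambda\,\ud\nu_{k-2}$ for $k\ge2$. Since $\Phi_j'(0)=\prod_i\phi_i'(0)$, we obtain
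\[
\sum_{k\ge j}\binom{k-1}{j-1}\,b_k=\theta(\lambda)^j,\qquad j\ge2 .
\]
The sequence $\hat\varrho(\lambda)^k$ solves the same equations, and both sequences lie in $[0,2^{-k}]$. Hence
\[
z\longmapsto\sum_{k\ge2}\big(b_k-\hat\varrho(\lambda)^k\big)z^{k-1}
\]
is holomorphic on $2\U$, and all its derivatives of positive order vanish at $z=1$. It is thus constant, and it vanishes at $z=0$. We conclude that $\int\CR(D)^\lambda\,\ud\nu_n=2^n\hat\varrho(\lambda)^{n+2}$. This proves~\eqref{eq:density} for almost every $t$.

\medskip

{\bf Step~3. Continuity.}
Summing over $n$, we find that $\nn\{K\subset\ee^t\U\}=\sum_n2^n\varrho_{n+2}(t)$ for almost every $t$. The left-hand side is monotone and the right-hand side is continuous, so they agree for every $t>0$. Consequently, $\nn\{\max_{z\in K}|z|=\ee^t\}=0$ for every $t>0$. By dominated convergence, the left-hand side of~\eqref{eq:density} is continuous in $t$.
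\end{proof}

\section{Arms in the annulus}\label{sec:annulus}

We now cut the annulus along an interface, lift to the universal cover, and apply the trace formula. Throughout this section,
\begin{equation}\label{eq:tq}
t:=\frac{2\pi^2}{\log(1/r)},\qquad q:=\ee^{-t}.
\end{equation}

\subsection{Lifting the interfaces}

Let $\Pi_\delta\colon\HH\to A_\delta$ be a conformal universal covering map whose deck group is generated by $z\mapsto q_\delta z$, with $q_\delta\in(0,1)$. We choose it so that moving towards $0$ corresponds to moving counterclockwise, and so that $\Pi_\delta$ converges to a covering map of $A$. Then $q_\delta\to q$. The lifted hexagons that meet a fixed compact subset of $\overline\HH\setminus\{0\}$ have diameters tending to zero.

An interface $\gamma$ that joins the two boundary components is \emph{positive} if it has black on its clockwise side. There are $N_\delta$ positive interfaces. By the BK inequality and the RSW estimates, there is $c>0$ such that, for all small $\delta$ and all $j$,
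\begin{equation}\label{eq:tails}
\PP[\text{there are }2j\text{ disjoint arms}]\le2(1-c)^j .
\end{equation}
In particular, $\E[N_\delta^2]$ is bounded.

Each lift of $\gamma$ to $\HH$ has a pair $(D,K)\in\LX$, defined as in Section~\ref{subsec:perc}. Exactly one lift satisfies $q_\delta<\CR(D)\le1$. Let $\mm_\delta$ be the expected counting measure of the pairs of all lifts of all positive interfaces.

The \emph{gap} of $\gamma$ is the part of $A_\delta\setminus H(\gamma)$ that joins the two boundary components. If $q_\delta K\subset D$, then the gap is the image under $\Pi_\delta$ of the upper half of $D\setminus q_\delta K$. It is then a discrete quad of modulus $\md(D\setminus q_\delta K)$. Otherwise, the hexagons adjacent to two consecutive lifts of $\gamma$ touch. In that case we say that the gap has modulus zero and empty word.

\begin{lemma}\label{lem:root}
Let $\sigma$ be a polychromatic cyclic word of length $n+2$. Then
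\begin{equation}\label{eq:root}
\sym(\sigma)\,\PP[\omega_\delta=\sigma]=2^{-n}\int_{q_\delta<\CR(D)\le1}\PP[\text{the word of the gap has length }n]\;\mm_\delta(\ud Y),
\end{equation}
where the probability on the right refers to independent fair colors in the gap determined by $Y$.
\end{lemma}

\begin{proof}
Write $\sigma$ as the cyclic word $\wh u\bl$, with $u\in\{\bl,\wh\}^n$. As in Lemma~\ref{lem:word}, if we read $\omega_\delta$ counterclockwise from a positive interface $\gamma$, we find $\wh$, then the word of the gap of $\gamma$, and then $\bl$. Hence the number of positive interfaces whose gap has word $u$ equals $\sym(\sigma)\,\one\{\omega_\delta=\sigma\}$. Given that $\gamma$ is a positive interface, the colors in its gap are independent and fair. Taking expectations and using the first part of Lemma~\ref{lem:word} gives~\eqref{eq:root}.
\end{proof}

\begin{lemma}\label{lem:vague}
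On the open set $\LO:=\{(D,K)\in\LX\colon qK\subset D\}$, the measures $\mm_\delta$ converge vaguely to $\mm$.
\end{lemma}

\begin{proof}
Let $(D,K)\in\LO$. Choose a test set $B\subset D$ with $qK$ in its interior. Then choose a bounded Jordan domain $\Omega\in\LD$ that contains $K$, such that $q\overline\Omega$ lies in the interior of $B$. The test ring $R=\Omega\setminus B$ satisfies $(D,K)\in E(R)$. For small $\delta$, its closure is at positive distance from its images under $z\mapsto q_\delta^{\,i}z$, $i\ne0$.

Hence $\Pi_\delta$ maps the main component of the lifted hexagons in $R$ injectively onto a discrete quad in $A_\delta$. With the inverse maps, these quads form an $R$-chart. The positive interfaces of this quad correspond exactly to the lifts whose pairs lie in $E(R)$. By Proposition~\ref{prop:measure}, $\mm_\delta$ converges to $\mm$ on $E(R)$. A partition of unity finishes the proof.
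\end{proof}

\subsection{Thin gaps}

\begin{lemma}\label{lem:thin}
Let $N_\delta^\eps$ be the number of positive interfaces whose gap has modulus less than $\eps$. Then
\[
\lim_{\eps\to0}\,\limsup_{\delta\to0}\,\E[N^\eps_\delta]=0 .
\]
\end{lemma}

\begin{proof}
By~\eqref{eq:tails} and the Cauchy--Schwarz inequality, it suffices to show the same for $\PP[N_\delta^\eps\ge1]$.

Suppose that the gap of $\gamma$ has modulus less than $\eps$. The extremal distance between its left and right sides is then less than $\eps/\pi$. Testing with the Euclidean metric, we find, for small $\delta$, a path in $A_\delta$ of length at most $\eta:=C\sqrt\eps$ whose lift joins two consecutive lifts of $\gamma$. Here $C$ depends only on $A$. The same is true when the modulus is zero. Between these two lifts lies a lift of an interface of the opposite orientation. So the lifted path meets three distinct lifted interfaces, each of which joins the two boundary components.

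Fix $d_0>0$ so small that every disc of radius $2d_0$ meets $A$ in a simply connected set and meets at most one boundary component. Let $\eta\ll d\ll d_0$. There are two cases.
\begin{itemize}
\item The short path is at distance at least $d$ from $\partial A$. Then six disjoint interface segments cross the annulus $\{2\eta<|z-x|<d/2\}$, for some $x$ in a fixed net of $O(\eta^{-2})$ points. This forces six arms of alternating colors. By (6A), the probability of this case is at most $C(d)\,\eta^{\alpha-2}$.
\item The short path comes within distance $d$ of $\partial A$. Then three disjoint interface segments cross $A_\delta\cap\{3d<|z-x|<d_0\}$, for some $x$ in a fixed net of $O(1/d)$ points of $\partial A$. Three consecutive such segments force two disjoint black paths and two disjoint white paths between the two circular arcs. As $\partial A$ is $C^2$, this region is a quad of modulus $\log(d_0/d)+O(1)$, with the two arcs as its left and right sides. By (CS) and the BK and Harris inequalities, the probability for a given $x$ is at most $Cd^{4/3}$ in the limit $\delta\to0$. The probability of this case is thus at most $Cd^{1/3}$.
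\end{itemize}
We let $\eps\to0$ first, and then $d\to0$.
\end{proof}

\subsection{Exact formulas --- proof of Theorem~\ref{thm:main} and its corollaries}\label{subsec:mainproof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $n=p-2$. Let $\zeta_\eps\colon[0,\infty)\to[0,1]$ be continuous, equal to $0$ on $[0,\eps/2]$ and to $1$ on $[\eps,\infty)$. Insert the factor $\zeta_\eps(\md(D\setminus q_\delta K))$ into the integral in~\eqref{eq:root}. This changes the integral by at most $\E[N_\delta^\eps]$.

By Lemma~\ref{lem:mod}, the new integrand is supported in a compact subset of $\LO$ that does not depend on $\delta$, for small $\delta$. If pairs $Y_\delta$ converge to $Y\in\LO$, then the gaps converge with modulus $\md(D\setminus qK)$. Also, $\mm$ gives no mass to $\{\CR(D)\in\{q,1\}\}$. By Lemma~\ref{lem:vague}, Proposition~\ref{prop:words}, and~\eqref{eq:weak}, the modified integral converges to
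\[
\int_{q<\CR(D)\le1}(\zeta_\eps\,\pp_n)\big(\md(D\setminus qK)\big)\,\mm(\ud Y)
=t\int(\zeta_\eps\,\pp_n)\big(\md(D\setminus qK)\big)\,\nn(\ud Y).
\]
We let $\eps\to0$, using Lemma~\ref{lem:thin}. Then we apply Theorem~\ref{thm:trace} with $G=\pp_n$, followed by Proposition~\ref{prop:density}. This gives
\begin{equation}\label{eq:open}
\sym(\sigma)\lim_{\delta\to0}\PP[\omega_\delta=\sigma]
=2^{-n}\,t\int\pp_n\big(\md(D\setminus qK)\big)\,\nn(\ud Y)
=\frac{t\,\varrho_p(t)}{\prod_{i\ge1}(1-\ee^{-it})} .
\end{equation}

It remains to express this in terms of $r$. By~\eqref{eq:tq}, we have $\ee^{-\pi^2/(6t)}=r^{1/12}$ and $\ee^{-4\pi^2/t}=r^2$. The modular transformation of Dedekind's eta function reads
\[
\ee^{-t/24}\prod_{i\ge1}(1-\ee^{-it})=\sqrt{\frac{2\pi}t}\;r^{1/12}\prod_{i\ge1}(1-r^{2i}).
\]
Substituting this and~\eqref{eq:rho} into~\eqref{eq:open}, we obtain
\[
\frac{3^{p/2}}{\sqrt{12}\,\prod_{i\ge1}(1-r^{2i})}\sum_{k\ge p}k\,c_{p,k}\,r^{\frac{k^2-1}{12}}=W_p(r).\qedhere
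\]
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arms}]
By~\eqref{eq:tails}, we may sum Theorem~\ref{thm:main} over all cyclic words $\sigma'$ that contain $\sigma$. A cyclic word $\sigma'$ of length $j$ has $j/\sym(\sigma')$ representatives in $\{\bl,\wh\}^j$, which gives the formula. By~\eqref{eq:cbound} and $n_j(\sigma)\le2^j$, the double series converges absolutely and may be ordered by powers of $r$. The leading term has $j=k=p$, with $c_{p,p}=1$ and $n_p(\sigma)=p/\sym(\sigma)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:cardy}]
We have $N_\delta=n$ if and only if $\omega_\delta$ has $2n$ changes of color. There are $2\binom p{2n}$ sequences of length $p$ with $2n$ cyclic changes of color. Hence the limit equals $\sum_p\frac2p\binom p{2n}W_p(r)$.

By~\eqref{eq:Wp}, the function $W_p$ is obtained from the power series $\hat\varrho^{\,p}$ in $\xi$ by the linear substitution
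\[
\xi^k\longmapsto\frac{k}{2\sqrt3}\;\frac{r^{(k^2-1)/12}}{\prod_{i\ge1}(1-r^{2i})} .
\]
We conclude by applying this substitution to
\[
\sum_{p\ge2n}\frac2p\binom p{2n}\hat\varrho^{\,p}
=\frac1n\Big(\frac{\hat\varrho}{1-\hat\varrho}\Big)^{2n}
=\frac{3^n}n\Big(\frac\xi{1+\xi^2}\Big)^{2n}
=\frac{3^n}n\sum_{k\ge n}(-1)^{k-n}\binom{k+n-1}{2n-1}\,\xi^{2k}.\qedhere
\]
\end{proof}

\appendix

\section{The hull of $\SLE_6$ --- proof of Lemma~\ref{lem:sle}}\label{app:sle}

The computation below is of the same type as those in~\cite{LSW01,SSW09}.

\begin{proof}[Proof of Lemma~\ref{lem:sle}]
Consider chordal $\SLE_6$ in $\HH$ from $1$ to $\infty$, with Loewner maps $g_t$ and driving function $W_t$. Let $T$ be the time at which $-1$ is swallowed. It is almost surely finite. Let $S$ be the union of $[-1,1]$, the closed hull at time $T$, and the mirror image of this hull. The map $z\mapsto-\frac12(z+1/z)$ sends $\U$ conformally onto $\hat\C\setminus[-1,1]$ and sends $0$ to $\infty$. We let $\phi(\U)$ be the preimage of $\hat\C\setminus S$.

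For a test set $B\subset\U$, the event $B\subset\phi(\U)$ says that the curve swallows $-1$ before it hits the image of $B$. By the locality of $\SLE_6$ and Cardy's formula for $\SLE_6$~\cite[Sections~2--3]{LSW01}, this has probability $\pi_1(\md(\U\setminus B))$.

Let $X_t:=g_t(-1)$, and let $V_t$ be the image under $g_t$ of the rightmost real point of the hull. The process $(V_t-W_t)/\sqrt6$ is a Bessel process of dimension $5/3$ started at zero and instantaneously reflected there, and
\[
\ud X_t=\frac{2\,\ud t}{X_t-W_t},\qquad\ud V_t=\frac{2\,\ud t}{V_t-W_t},\qquad t<T .
\]
Set $L_t:=V_t-X_t$ and $Z_t:=(V_t-W_t)/L_t\in[0,1]$. Then $L$ is increasing, $L_0=2$, $Z_0=0$, and $Z_T=1$. By reflection, $g_T$ maps $\hat\C\setminus S$ onto the complement of an interval of length $L_T$, with derivative one at infinity. Hence $\phi'(0)=2/L_T$.

Let $F$ be smooth on $[0,1)$. By It\^o's formula, $L_t^{-\lambda}F(Z_t)$ has drift
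\[
\frac{L_t^{-\lambda-2}}{Z_t(1-Z_t)}\Big(3Z_t(1-Z_t)F''(Z_t)+2(1-2Z_t)F'(Z_t)-2\lambda F(Z_t)\Big)
\]
at almost every time. The drift vanishes for
\[
F(z)={}_2F_1\Big(\frac{1+y}6,\frac{1-y}6;\frac23;z\Big),\qquad y:=\sqrt{1-24\lambda}.
\]
This function is continuous on $[0,1]$, and $F(0)=1$. By Gauss's formula and the reflection formula for the Gamma function,
\[
F(1)=\frac{\Gamma(\frac23)\,\Gamma(\frac13)}{\Gamma(\frac12-\frac y6)\,\Gamma(\frac12+\frac y6)}=\frac2{\sqrt3}\cos\frac{\pi y}6 .
\]
For $\lambda\ge0$, the local martingale $L_t^{-\lambda}F(Z_t)$ is bounded. Optional stopping gives $\E[(2/L_T)^\lambda]=1/F(1)$, which is~\eqref{eq:theta}.
\end{proof}

\end{document}
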